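\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\fint}{\int^{\mathrm{f}}}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\dbar}{\bar\partial}
\numberwithin{equation}{section}

\begin{document}
\title{A Closed Formula for the Singularity of the Bergman Kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary singularity of the Bergman kernel of a strictly pseudoconvex domain can be expanded in Weyl invariants of Fefferman's ambient metric. The universal constants in this expansion have been computed only in low weight. We determine all of them, in every dimension, including those of the logarithmic term. For any defining function, the singularity is the Laplace transform of the exponential of a sum over strongly connected directed graphs. The same sum gives the singularity of the Szeg\H{o} kernel. As applications we compute the linear and quadratic parts of all the coefficients, the boundary value of the logarithmic term, and the next obstruction to its vanishing.
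\end{abstract}

\maketitle

\section*{Introduction}
Let $\Omega=\{r>0\}\subset\C^n$ be a smoothly bounded strictly pseudoconvex domain. Fefferman~\cite{Fe1} proved that its Bergman kernel has the form $\varphi r^{-n-1}+\psi\log r$ on the diagonal, with $\varphi$ and $\psi$ smooth up to the boundary. In~\cite{Fe3} he proposed to describe $\varphi$ and $\psi$ in the way one describes the coefficients of the heat kernel. Parabolic invariant theory was created for this purpose. It shows that the singularity is a combination of Weyl invariants of an ambient K\"ahler-Lorentz metric. This is due to Fefferman~\cite{Fe3} and Bailey-Eastwood-Graham~\cite{BEG} for $\varphi$, and to Hirachi~\cite{Hi1} for $\psi$.

Invariant theory does not say which combination occurs. Kashiwara~\cite{Ka} characterized the singularity microlocally, and Boutet de Monvel~\cite{Bo} turned this into an algorithm in normal coordinates. The universal constants have then been found one weight at a time, mostly for $n=2$, by Graham~\cite{Gr}, Hirachi-Komatsu-Nakazawa~\cite{HKN} and others (see the survey~\cite{HK}). To our knowledge, no general formula is available. In conformal geometry, Ponge~\cite{Po} gave such a formula for the logarithmic singularities of the Green functions of the conformal powers of the Laplacian. They are multiples of the heat invariants of the ambient metric. This suggests that Fefferman's original problem should have an answer of the same kind.

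The main result of this paper gives that answer (Theorem~\ref{thm:main}). Let $r$ be any defining function, $J[r]$ its Monge-Amp\`ere determinant, and $\Phi=-|z_0|^2r$ the ambient potential. Then, modulo functions smooth up to the boundary,
\[
K(z,z)\equiv\frac{J[r]}{\pi^n}\int_1^\infty e^{-tr}\,t^n\exp\Bigl(\sum_\Gamma\frac{(-1)^{v(\Gamma)+1}}{|\Aut\Gamma|}\,W_\Gamma[\Phi]\,t^{v(\Gamma)-e(\Gamma)}\Bigr)dt .
\]
Here $\Gamma$ runs over the strongly connected directed graphs whose vertices have degree at least $3$, and $v(\Gamma)$ and $e(\Gamma)$ are the numbers of vertices and edges. The function $W_\Gamma[\Phi]$ is the contraction of partial derivatives of $\Phi$ described by $\Gamma$, taken at $z_0=1$. Replacing $t^n$ by $t^{n-1}$ gives the Szeg\H{o} kernel.

Thus a single sequence of K\"ahler invariants, independent of $n$, governs both kernels, their poles and their logarithmic terms. We deduce Fefferman's expansion with all its constants (Theorem~\ref{thm:fefferman}) and the boundary value of $\psi$ (Theorem~\ref{thm:log}). The vanishing of $\psi$ is the subject of Ramadanov's conjecture~\cite{Ra}; see~\cite{EZ} for counterexamples in complex manifolds and~\cite{GKLS} for recent work. Our formula turns this condition into an explicit system of equations, and we compute the quadratic part of the first equation that has no linear part (Theorem~\ref{thm:second}). We do not decide the conjecture.

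The proof uses no invariant theory. Its starting point is Kashiwara's idea that the Bergman kernel is inverse to the characteristic function of $\Omega$. We write both as Laplace integrals. The two Laplace variables can then be read as the extra ambient coordinate $z_0$ and its conjugate. This turns the reproducing property on $\Omega$ into the formal reproducing property of the weight $e^{-k\Phi}$ on the ambient space, which makes sense although the ambient metric is indefinite.

The relation between boundary singularities and the asymptotics of weights $e^{-k\Phi}$ is well known for circle bundles~\cite{Ca,Ze}. There $\Phi$ is a potential on the base, and the coefficients were studied by Lu~\cite{Lu} and Engli\v{s}~\cite{En1}, and expressed as graph sums by Xu~\cite{Xu1,Xu2} (see also Gammelgaard~\cite{Ga}). The new point is that the ambient space makes this theory available for an arbitrary domain.

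The paper is arranged as follows. Section~\ref{sec:kernels} recalls the structure of the two kernels, and Section~\ref{sec:formal} the rules of formal integration. In Section~\ref{sec:graphs}, we study the Bergman coefficients of a K\"ahler potential. Section~\ref{sec:ambient} is about the ambient metric. In Section~\ref{sec:main}, we state the main theorem and draw its consequences. The main theorem is proved in Section~\ref{sec:proof}.

\section{The Bergman and Szeg\H{o} Kernels}\label{sec:kernels}
Throughout, $\Omega\subset\C^n$, $n\geq2$, is a bounded strictly pseudoconvex domain with smooth boundary. A \emph{defining function} is a smooth function $r$ near $\bO$ with $\Omega=\{r>0\}$ and $dr\neq0$ on $\dO$. With $dV$ the Lebesgue measure, set
\[
\mu_0=1_\Omega\,dV,\qquad \mu_{-1}=\delta(r)\,dV .
\]
Every smooth positive measure on $\dO$ is of the form $\mu_{-1}$ for some $r$. For $\alpha\in\{0,-1\}$, let $K_\alpha(z,w)$ be the reproducing kernel of the closure in $L^2(\mu_\alpha)$ of the holomorphic functions smooth on $\bO$. Thus $K_0$ is the Bergman kernel and $K_{-1}$ is the Szeg\H{o} kernel. For every $\tau_0>0$, Fourier inversion gives
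\begin{equation}\label{eq:fourier}
\mu_\alpha=\Bigl(\frac1{2\pi}\int_\R e^{\tau r}\,\tau^{-\alpha-1}\,d\theta\Bigr)dV,\qquad \tau=\tau_0+i\theta,
\end{equation}
in the sense of distributions.

A \emph{symbol of order} $m\in\mathbb{Z}$ is a formal sum $b=\sum_{j\geq0}b_j(z)t^{m-j}$, with $b_j$ smooth near $\dO$. Any asymptotic sum of it defines a function $\int_1^\infty e^{-tr}b\,dt$, which is unique modulo functions smooth up to $\dO$. We write $\equiv$ for equality modulo such functions. For integers $\ell\geq0$,
\begin{equation}\label{eq:laplace}
\int_1^\infty e^{-tr}t^{\ell}\,dt\equiv\frac{\ell!}{r^{\ell+1}},\qquad
\int_1^\infty e^{-tr}t^{-\ell-1}\,dt\equiv-\frac{(-r)^\ell}{\ell!}\log r .
\end{equation}

A \emph{polarization} of a smooth function $u$ is a smooth function $u(z,\bar w)$ that equals $u$ on the diagonal, and whose derivatives in $\bar z$ and $w$ vanish there to infinite order. Its Taylor series at a diagonal point is obtained from that of $u$ by substituting $\bar w$ for $\bar z$. When $-r$ is strictly plurisubharmonic near $\dO$, we choose a polarization such that, for some $c>0$ and all $z,w$ close to each other and to $\dO$,
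\begin{equation}\label{eq:phase}
r(w,\bar z)=\overline{r(z,\bar w)},\qquad 2\operatorname{Re}r(z,\bar w)\geq r(z)+r(w)+c|z-w|^2 .
\end{equation}

\begin{theorem}[Boutet de Monvel-Sj\"ostrand~\cite{BS}; see also~\cite{En2}]\label{thm:BS}
Assume that $-r$ is strictly plurisubharmonic near $\dO$. The kernel $K_\alpha$ is smooth on $\bO\times\bO$ away from the diagonal of $\dO$. There is a symbol $b$ of order $n+\alpha$ such that, near that diagonal and modulo $C^\infty(\bO\times\bO)$,
\begin{equation}\label{eq:BS}
K_\alpha(z,w)=\int_1^\infty e^{-tr(z,\bar w)}\,b(z,\bar w,t)\,dt,
\end{equation}
where $b(z,\bar w,t)$ is an asymptotic sum of $\sum b_j(z,\bar w)t^{n+\alpha-j}$.
\end{theorem}

We shall also use two standard consequences of the regularity of the $\dbar$-Neumann problem~\cite{FK} and of Theorem~\ref{thm:BS}. First, the operator with kernel $K_\alpha$ is continuous from $C^\infty(\bO)$ to itself. Second, for $f\in C^\infty(\bO)$, each $C^k$-norm of the difference between $f$ and its Bergman projection is bounded by some $C^{k'}$-norm of $\dbar f$.

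\section{Formal Integrals}\label{sec:formal}
Let $\Psi(x)$ be a complex formal power series in $d$ variables, with $\Psi(0)=0$, $d\Psi(0)=0$ and invertible Hessian $H$. Let $\Psi_{\geq3}$ be its part of degree at least $3$. For a formal amplitude $a(x,k)$, put
\[
\fint e^{k\Psi}a\,dx:=\Bigl(\frac{2\pi}k\Bigr)^{d/2}\det(-H)^{-1/2}\Bigl[\exp\Bigl(-\frac1{2k}\langle H^{-1}\partial,\partial\rangle\Bigr)\bigl(e^{k\Psi_{\geq3}}a\bigr)\Bigr]_{x=0}.
\]
This is a formal series in $1/k$, defined up to the sign of the square root. We need three rules.

\smallskip\noindent(F1) Let $\Psi$ be smooth on $\R^d$ with $\operatorname{Re}\Psi\leq0$, and let $a$ have compact support. Assume that $0$ is the only point of this support where $\operatorname{Re}\Psi$ and $d\Psi$ both vanish. Then the formal integral is the asymptotic expansion of the actual one as $k\to\infty$ (see~\cite[Theorems 7.7.1 and 7.7.5]{Ho}).

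\smallskip\noindent(F2) Up to sign, the formal integral obeys the usual rule under complex formal changes of variables. For real changes of variables and purely imaginary $\Psi$ this follows from (F1). At each order it is a rational identity between Taylor coefficients, so it holds in general.

\smallskip\noindent(F3) Let $x=(W,\bar W)\in\C^N\times\C^N$, where $W$ and $\bar W$ are independent variables, and let $dV$ be the complexified Lebesgue measure. Suppose that $\Psi=-W\cdot\bar W+u$, where the part of $u$ of degree at most $2$ is a quadratic form $q(W)$ in $W$ alone. Then
\[
\fint e^{k\Psi}a\,dV=\pm\Bigl(\frac\pi k\Bigr)^N\Bigl[\exp\Bigl(\frac1k\,\partial_W\cdot\partial_{\bar W}\Bigr)\bigl(e^{ku}a\bigr)\Bigr]_{0}.
\]
For $q=0$ this is the definition. In general, $\det H$ does not depend on $q$, and for small $q$ the Gaussian moments can be computed by expanding $e^{kq}$. This expansion terminates on each monomial, because the powers of $W$ and $\bar W$ must match. Both sides are therefore polynomial in $q$ at each order, and they agree for all $q$.

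\section{The Bergman Coefficients of a K\"ahler Potential}\label{sec:graphs}
Let $\Phi$ be a smooth real function on an open subset of $\C^N$ such that the matrix $(\Phi_{I\bar J})$ is invertible. It defines a K\"ahler metric of some signature. We write $\Delta=\Phi^{I\bar J}\partial_I\partial_{\bar J}$ and $\kappa=-\Delta\log|\det(\Phi_{I\bar J})|$.

By a \emph{graph} we mean a finite directed graph, with loops and multiple edges allowed. Automorphisms act on both vertices and edges. A graph is \emph{strongly connected} if any vertex can be joined to any other by a directed path. Let $\mathcal G$ be the set of isomorphism classes of strongly connected graphs in which every vertex has degree at least $3$, a loop counting twice. As $2e(\Gamma)\geq3v(\Gamma)$, only finitely many $\Gamma\in\mathcal G$ have a given value of $e(\Gamma)-v(\Gamma)$, and this value is positive.

For $\Gamma\in\mathcal G$, place $\partial^p\dbar^q\Phi$ at each vertex with $p$ outgoing and $q$ incoming edges. Along each edge, contract a holomorphic index at its source with an antiholomorphic index at its target, using $\Phi^{I\bar J}$. Call the result $W_\Gamma[\Phi]$. Note that $p,q\geq1$ at every vertex.

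\begin{definition}
The \emph{Bergman coefficients} $a_j=a_j[\Phi]$ are defined by
\begin{equation}\label{eq:aj}
\sum_{j\geq0}a_jk^{-j}=\exp\Bigl(\sum_{\Gamma\in\mathcal G}\frac{(-1)^{v(\Gamma)+1}}{|\Aut\Gamma|}\,W_\Gamma[\Phi]\,k^{v(\Gamma)-e(\Gamma)}\Bigr).
\end{equation}
We also set $B=(k/\pi)^N\det(\Phi_{I\bar J})\sum_ja_jk^{-j}$.
\end{definition}

The coefficient $a_j$ has \emph{weight} $j$, in the sense that $a_j[c\Phi]=c^{-j}a_j[\Phi]$ for constants $c$.

\begin{example}
We have $a_0=1$. Two graphs contribute to $a_1$: a vertex with two loops, and two vertices joined by two edges in one direction and one edge in the other. Each has two automorphisms, and together they give $a_1=-\frac12\kappa$.
\end{example}

In positive signature, the existence of an amplitude with the next property is classical (see~\cite{BBS,En1}), and graph formulas of this kind are in~\cite{Xu1,Xu2}. We give a direct proof of the version we need. The cancellation at its end is the usual inclusion-exclusion for directed graphs~\cite{Ro}.

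\begin{proposition}\label{prop:reproducing}
Fix a point $Z$. Let $G(W)$ and $S(W)$ be holomorphic formal series at $Z$, with $S(W)=\Phi(W,\bar Z)+O(|W-Z|^2)$. Then
\[
\fint e^{k(\Phi(Z,\bar W)-\Phi(W,\bar W)+S(W)-S(Z))}\,B(Z,\bar W,k)\,G(W)\,dV=\pm G(Z).
\]
\end{proposition}
\begin{proof}
Take $Z=0$. Subtracting from $\Phi$ its terms in $W$ alone and in $\bar W$ alone does not change $B$. After a linear change of $W$ we may thus assume that $\Phi=W\cdot\bar W+f$, where $f=O(|W|^3)$ and every monomial of $f$ involves both $W$ and $\bar W$. The phase becomes $-W\cdot\bar W-f+h(W)$, with $h$ holomorphic and $h=O(|W|^2)$.

Consider all strongly connected graphs with at least one edge, now allowing vertices of degree $2$. Put the derivatives of $-kf$ at $(0,\bar W)$ on the vertices, contract the edges with $k^{-1}\delta^{I\bar J}$, and divide by the order of the automorphism group. Let $T(\bar W)$ be the sum of these terms. With $F=(f_{I\bar J})(0,\bar W)$, the cycles contribute
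\[
\sum_{v\geq1}\frac{(-1)^v}{v}\operatorname{tr}F^v=-\log\det(1+F).
\]
Every other graph arises from a unique $\Gamma\in\mathcal G$ by subdividing edges. Summing over the subdivisions of an edge gives $\sum_s(-F)^s=(1+F)^{-1}$, which is the inverse of $(\Phi_{I\bar J})$. Hence $B(0,\bar W,k)=(k/\pi)^Ne^{-T}$. By (F3), it remains to prove that
\begin{equation}\label{eq:wick}
\Bigl[\exp\Bigl(\frac1k\,\partial_W\cdot\partial_{\bar W}\Bigr)\bigl(e^{-kf}e^{kh}e^{-T}G\bigr)\Bigr]_0=G(0).
\end{equation}

By Wick's rule, the left-hand side is a sum over graphs with vertices of type $f$, vertices of type $h$, and one vertex of type $G$. Each edge goes from a $W$-derivative to a $\bar W$-derivative, so all edges end at $f$-vertices. Call a strongly connected component of $f$-vertices \emph{terminal} if no edge leaves it.

Since $T$ depends on $\bar W$ alone, each factor $-T$ produces a terminal component, with an extra sign $-1$. Conversely, every $f$-vertex has an outgoing edge. So every terminal component contains an edge and can be produced in this way. The left-hand side of~\eqref{eq:wick} is therefore the Wick expansion of $e^{-kf}e^{kh}G$, with each graph multiplied by
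\[
\sum_{\mathcal S}(-1)^{|\mathcal S|},
\]
where $\mathcal S$ runs over the subsets of its set of terminal components. A graph with an $f$-vertex has a terminal component, so this factor is $0$. A graph without $f$-vertices has no edges, hence no $h$-vertices. What remains is $G(0)$.
\end{proof}

A \emph{Weyl invariant} is a linear combination of complete contractions of covariant derivatives of the curvature tensor $R$.

\begin{proposition}\label{prop:weyl}
The function $a_j$ does not depend on the holomorphic coordinates. It is a Weyl invariant of weight $j$, with rational coefficients that depend neither on the dimension nor on the signature.
\end{proposition}
\begin{proof}
Take $S=\Phi(\cdot,\bar Z)$ in Proposition~\ref{prop:reproducing}. Then $B(Z,\bar W,k)$ is, up to sign, the only antiholomorphic amplitude with the stated property. Indeed, let $\sum c_{\beta j}\bar W^\beta k^{-j}$ be a nonzero amplitude, in the coordinates of the previous proof. Choose $c_{\beta j}\neq0$ with $|\beta|+2j$ minimal. Then the integral against $G=W^\beta$ has the nonzero leading term $\pm(\pi/k)^N\beta!\,c_{\beta j}k^{-j-|\beta|}$.

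By (F2) and this uniqueness, $B$ transforms like $\det(\Phi_{I\bar J})$ under changes of coordinates. So each $a_j$ is a scalar. Now use K\"ahler normal coordinates, in which $f$ has only terms of bidegree $(p,q)$ with $p,q\geq2$. The derivatives of $f$ at the origin are universal polynomials in the covariant derivatives of $R$, and the claim follows from~\eqref{eq:aj}.
\end{proof}

For $p,q\geq2$, put $R^{(p,q)}=\bar\nabla^{q-2}\nabla^{p-2}R$. Let $\|R^{(p,q)}\|^2$ be its complete contraction with its conjugate, which can have either sign in indefinite signature. A \emph{Ricci term} is a complete contraction in which some factor is a covariant derivative, of order $\geq0$, of the Ricci tensor.

\begin{proposition}\label{prop:quadratic}
For $j\geq1$ we have
\begin{equation}\label{eq:split}
a_j=-\frac{\Delta^{j-1}\kappa}{(j+1)!}+a_j^\circ+(\text{Ricci terms with at least two factors}),
\end{equation}
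where $a_j^\circ$ is a Weyl invariant of the form
\begin{equation}\label{eq:quadratic}
a_j^\circ=\sum_{\substack{p+q=j+2\\ p,q\geq2}}\frac{(p-1)(q-1)}{2(j+1)\,p!\,q!}\,\|R^{(p,q)}\|^2+(\text{terms with at least three factors}).
\end{equation}
\end{proposition}
\begin{proof}
Work in normal coordinates, and let $\Delta_0=\partial_W\cdot\partial_{\bar W}$. The derivatives of $f$ of type $(p,q)$ at the origin equal $-R^{(p,q)}$, up to quadratic terms. The function $\ell=\log\det(\Phi_{I\bar J})$ has no purely holomorphic or antiholomorphic terms. So its Taylor coefficients are given by those of the Ricci tensor $-\partial\dbar\ell$. Moreover,
\[
\Delta_0f=\ell+\tfrac12f_{I\bar J}f_{J\bar I}+O(f^3).
\]
Compute modulo Ricci terms with at least two factors and terms with at least three factors. Then we may drop all products of graphs in~\eqref{eq:aj}, and all graphs with two vertices and a loop.

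The graph with one vertex contributes
\[
\frac{\Delta_0^{j+1}f}{(j+1)!}=-\frac{\Delta^{j-1}\kappa}{(j+1)!}+\frac1{2(j+1)!}\sum_{p+q=j+2}\binom j{p-1}\|R^{(p,q)}\|^2 .
\]
The graphs with two vertices contribute $-\sum_{p+q=j+2}\|R^{(p,q)}\|^2/(2\,p!\,q!)$. Since $pq-(j+1)=(p-1)(q-1)$, these add up to~\eqref{eq:split} and~\eqref{eq:quadratic}.
\end{proof}

\begin{remark}\label{rem:lu}
We set $a_0^\circ=1$. Formula~\eqref{eq:quadratic} gives $a_1^\circ=0$ and $a_2^\circ=\frac1{24}\|R\|^2$. The Tian-Yau-Zelditch coefficients correspond to the weight $e^{-k\Phi+\ell}$, so they agree with $a_j^\circ$ modulo Ricci terms. By Lu's formula~\cite{Lu} we may thus take $a_3^\circ=\frac1{48}\Delta\|R\|^2$.
\end{remark}

\section{The Ambient K\"ahler-Lorentz Metric}\label{sec:ambient}
Let $r$ be a defining function of $\Omega$. Its Monge-Amp\`ere determinant
\[
J[r]=(-1)^n\det\begin{pmatrix}r&r_{\bar j}\\ r_i&r_{i\bar j}\end{pmatrix}
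\]
is positive near $\dO$. Following Fefferman~\cite{Fe2}, consider on $\C^*\times\C^n$, near $\C^*\times\dO$, the potential
\[
\Phi(z_0,z)=-|z_0|^2r(z).
\]
We have $\det(\Phi_{I\bar J})=-|z_0|^{2n}J[r]$. Hence $\Phi$ defines a K\"ahler-Lorentz metric, the \emph{ambient metric} of $r$, with Ricci tensor $-\partial\dbar\log J[r]$. The sign of $\Phi$ is chosen so that this metric is positive on the holomorphic tangent space of $\dO$.

For a Weyl invariant $I$ of weight $j$, let $\tilde I(z)$ be the value of $I[\Phi]$ at $(1,z)$. By homogeneity,
\begin{equation}\label{eq:homogeneity}
I[\Phi](z_0,z)=|z_0|^{-2j}\,\tilde I(z).
\end{equation}
In particular we obtain functions $\tilde a_j$ and $\tilde a_j^\circ$ near $\dO$. They are polynomials in $J[r]^{-1}$ and the derivatives of $r$.

The $(1,0)$-gradient of $\Phi$ is the Euler field $z_0\partial_{z_0}$, and $\Delta\Phi=n+1$. So, if $u=|z_0|^{2d}u(z)$, then
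\begin{equation}\label{eq:sl2}
\Delta(\Phi^mu)=\Phi^m\Delta u+m(m+n+2d)\,\Phi^{m-1}u .
\end{equation}

By~\cite{Fe2} there are defining functions such that
\begin{equation}\label{eq:MA}
J[r]=1+\eta\,r^{n+1},\qquad \eta\in C^\infty .
\end{equation}
The restriction of $\eta$ to $\dO$ is the obstruction to solving $J[r]=1$ smoothly. The next lemma is essentially in~\cite{Fe3}.

\begin{lemma}\label{lem:ricci}
Assume~\eqref{eq:MA}, and let $I$ be a Ricci term of weight $j\leq n+1$. Then $\tilde I=O(r^{n+1-j})$. If $I$ has at least two factors, then $\tilde I=O(r^{n+2-j})$.
\end{lemma}
\begin{proof}
If $F$ is a local biholomorphism, then $r'=|\det F'|^{-2/(n+1)}\,r\circ F$ satisfies $J[r']=J[r]\circ F$, and the ambient metrics of $r$ and $r'$ are isometric. We may thus place a given boundary point at the origin and assume that
\[
r=r_0+O(|z_n||z|+|z|^3),\qquad r_0=c\,(2\operatorname{Re}z_n-|z'|^2).
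\]
Let $\delta_\varepsilon(z)=(\varepsilon z',\varepsilon^2z_n)$ and $r_\varepsilon=\varepsilon^{-2}r\circ\delta_\varepsilon$. Then, locally in $C^\infty$,
\[
r_\varepsilon=r_0+O(\varepsilon),\qquad J[r_\varepsilon]=J[r]\circ\delta_\varepsilon=1+O(\varepsilon^{2n+2}).
\]
The ambient metric of $r_0$ is flat. So that of $r_\varepsilon$ has curvature $O(\varepsilon)$ and Ricci tensor $O(\varepsilon^{2n+2})$, together with all derivatives.

The value of $\tilde I$ at $(0,\varepsilon^2)$ is $\varepsilon^{-2j}$ times the value at $(0,1)$ of the same invariant for $r_\varepsilon$. It is therefore $O(\varepsilon^{2n+2-2j})$, and $O(\varepsilon^{2n+3-2j})$ if there is a second factor. As $r(0,\varepsilon^2)\sim2c\varepsilon^2$ and $\tilde I$ is smooth, the lemma follows.
\end{proof}

\section{The Singularities of the Bergman and Szeg\H{o} Kernels}\label{sec:main}
We can now state the main result.

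\begin{theorem}\label{thm:main}
Let $\Omega\subset\C^n$ be a bounded strictly pseudoconvex domain with smooth boundary, and let $r$ be any defining function. For $\alpha\in\{0,-1\}$,
\begin{equation}\label{eq:main}
K_\alpha(z,z)\equiv\frac{J[r]}{\pi^n}\int_1^\infty e^{-tr}\sum_{j\geq0}\tilde a_j\,t^{n+\alpha-j}\,dt,
\end{equation}
where the $\tilde a_j$ are the Bergman coefficients~\eqref{eq:aj} of the ambient potential $-|z_0|^2r$. Equivalently,
\begin{equation}\label{eq:main2}
K_\alpha(z,z)\equiv\frac{J[r]}{\pi^n}\sum_{j=0}^{n+\alpha}\frac{(n+\alpha-j)!\;\tilde a_j}{r^{n+\alpha+1-j}}+\psi_\alpha\log r,\qquad
\psi_\alpha\sim-\frac{J[r]}{\pi^n}\sum_{i\geq0}\frac{(-r)^i}{i!}\,\tilde a_{n+\alpha+1+i}.
\end{equation}
\end{theorem}

\begin{remark}
For the unit ball and $r=1-|z|^2$ the ambient metric is flat, and we recover $K_0=n!\,\pi^{-n}r^{-n-1}$. In general, \eqref{eq:aj} can be evaluated in any holomorphic coordinates. No normal form and no solution of the Monge-Amp\`ere equation is needed.
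\end{remark}

When $r$ satisfies~\eqref{eq:MA}, the measure $\mu_{-1}$ is Fefferman's invariant surface measure, and we obtain the expansion of~\cite{Fe3,BEG} with its constants.

\begin{theorem}\label{thm:fefferman}
Assume~\eqref{eq:MA}. Then, for $\alpha\in\{0,-1\}$,
\[
K_\alpha(z,z)\equiv\frac1{\pi^n}\sum_{j=0}^{n+\alpha}\frac{(n+\alpha-j)!\;\tilde a_j^\circ}{r^{n+\alpha+1-j}}+\psi_\alpha\log r .
\]
\end{theorem}
\begin{proof}
We have $J[r]=1+O(r^{n+1})$, and $\tilde a_j-\tilde a_j^\circ=O(r^{n+1-j})$ by~\eqref{eq:split} and Lemma~\ref{lem:ricci}. These errors contribute smooth terms to~\eqref{eq:main2}.
\end{proof}

\begin{example}
For $n\geq3$, Remark~\ref{rem:lu} shows that the expansion of $\pi^nK_0(z,z)$ starts with
\[
\frac{n!}{r^{n+1}}+\frac{(n-2)!}{24}\,\frac{\|R\|^2}{r^{n-1}}+\frac{(n-3)!}{48}\,\frac{\Delta\|R\|^2}{r^{n-2}},
\]
where $R$ is the ambient curvature. The second term is known (see~\cite{Gr,HK}). The quadratic parts of all further terms are given by~\eqref{eq:quadratic}.
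\end{example}

\begin{remark}
A link between the expansions of the two kernels was found by Hirachi~\cite{Hi2}. In terms of the $\tilde a_j$, they differ only by explicit factorials and a shift.
\end{remark}

\begin{remark}
Under~\eqref{eq:MA}, the factor $J[r]$ in $\psi_\alpha$ can itself be expanded in Weyl invariants. By~\eqref{eq:sl2}, if $i>n$ and $u=|z_0|^{-2i}u(z)$, then $\Delta^i(\Phi^iu)$ is a nonzero constant multiple of $u$ on $\{\Phi=0\}$. An induction on the order of vanishing then gives $\log J[r]\sim\sum_{i>n}c_i\Phi^i\Delta^{i-1}\kappa$, with constants $c_i$ depending only on $n$. So~\eqref{eq:main2} also yields an expansion of the logarithmic term of the type obtained in~\cite{Hi1}.
\end{remark}

\begin{theorem}\label{thm:log}
Assume~\eqref{eq:MA}. Then, on $\dO$,
\[
\psi_0=-\frac1{\pi^n}\Bigl(\frac{(n+1)!}{n+2}\,\eta+\tilde a^\circ_{n+1}\Bigr),\qquad \psi_{-1}=-\frac1{\pi^n}\,\tilde a_n^\circ .
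\]
\end{theorem}
\begin{proof}
On $\dO$ we have $\psi_\alpha=-\pi^{-n}\tilde a_{n+\alpha+1}$. By Lemma~\ref{lem:ricci}, the only Ricci term that survives is the linear term of $a_{n+1}$, namely $\Delta^{n+1}\log J[r]/(n+2)!$. Write
\[
\log J[r]=(-\Phi)^{n+1}|z_0|^{-2n-2}\bigl(\eta+O(r)\bigr).
\]
By~\eqref{eq:sl2}, at $z_0=1$ and on $\dO$,
\[
\Delta^{n+1}\log J[r]=(-1)^{n+1}\prod_{m=1}^{n+1}m(m-n-2)\cdot\eta=\bigl((n+1)!\bigr)^2\eta .
\]
This gives the result.
\end{proof}

\begin{remark}
Let $r(1+\eta_1r^{n+1}\log r+\cdots)$ be a formal solution of $J=1$, so that $\eta=(n+2)\eta_1$ on $\dO$. For $n=2$ there is no nonlinear CR invariant of weight $3$, and we find $\psi_0=\frac2{\pi^2}(-3\eta_1)$ on $\dO$. This is Graham's formula~\cite{Gr}.
\end{remark}

For $n=2$, the solution of the local form of Ramadanov's conjecture rests on a CR invariant of weight $4$ that is quadratic in the curvature and appears in the first normal derivative of $\psi_0$ (see~\cite{Gr}). The next result identifies its counterpart in every dimension.

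\begin{theorem}\label{thm:second}
Let $I=(n+3)a_{n+2}-\Delta a_{n+1}$. If $\psi_0=O(r^2)$ on an open subset of $\dO$, then $\tilde I=0$ there. The Weyl invariant $I$ has no linear term. Modulo Ricci terms with at least two factors and terms with at least three factors,
\[
I=\frac12\sum_{\substack{p+q=n+4\\ p,q\geq2}}\frac{\|R^{(p,q)}\|^2}{p!\,q!}.
\]
\end{theorem}
\begin{proof}
By~\eqref{eq:main2} and~\eqref{eq:homogeneity}, the hypothesis says that $a_{n+1}+\Phi a_{n+2}=O(\Phi^2)$. Applying $\Delta$ and using~\eqref{eq:sl2} gives $I=0$ on $\{\Phi=0\}$.

The linear terms of $I$ cancel by~\eqref{eq:split}. Modulo the terms we neglect,
\[
\Delta\|R^{(p,q)}\|^2=\|R^{(p+1,q)}\|^2+\|R^{(p,q+1)}\|^2 .
\]
So, by~\eqref{eq:quadratic}, the coefficient of $\|R^{(p,q)}\|^2/(2\,p!\,q!)$ in $I$ is
\[
(p-1)(q-1)-\frac{p(p-2)(q-1)+q(q-2)(p-1)}{n+2}.
\]
As $p+q-2=n+2$, this equals $1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
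The two forms of the theorem are equivalent by~\eqref{eq:laplace}. We test both sides against a family of peak functions at each boundary point. There are five steps.

\begin{step}
We may assume that $-r$ is strictly plurisubharmonic near $\dO$.
\end{step}

Near $\dO$, put $r_\nu=r-\nu r^2$. The measures $\mu_\alpha$ are the same for $r_\nu$ and $r$, and $J[r_\nu]=J[r]$ on $\dO$. Hence the Taylor coefficients of $J[r_\nu]$ and $\tilde a_j[r_\nu]$ along $\dO$ are polynomials in $\nu$.

Write the right-hand side of~\eqref{eq:main2} for $r_\nu$ as $\varphi^\nu r^{-n-\alpha-1}+\psi^\nu\log r$, modulo smooth functions. The Taylor coefficients of $\varphi^\nu$ and $\psi^\nu$ along $\dO$ are again polynomials in $\nu$. For large $\nu$, the function $-r_\nu$ is strictly plurisubharmonic near $\dO$. So if the theorem holds for such defining functions, it holds for all large $\nu$, and then for $\nu=0$.

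\medskip
From now on we make this assumption, so that~\eqref{eq:phase} holds. Fix $p\in\dO$, and let $\chi$ be a cutoff function equal to $1$ near $p$, with small support. For large $\lambda$ and any symbol $b$, define
\[
f_\lambda(w)=\chi(w)\,e^{-\lambda r(w,\bar p)},\qquad
\Lambda_b(p,\lambda)=\int_1^\infty\Bigl(\int e^{-tr(p,\bar w)}\,b(p,\bar w,t)\,f_\lambda(w)\,d\mu_\alpha(w)\Bigr)dt .
\]

\begin{step}\label{step:expansion}
The integral $\Lambda_b$ converges. Let $Z=(1,p)$, $W=(w_0,w)$ and $S(W)=-r(w,\bar p)$. Then, as $\lambda\to\infty$,
\begin{equation}\label{eq:ambient-integral}
\Lambda_b(p,\lambda)\sim\pm\frac{\lambda^{1-\alpha}}\pi\fint e^{\lambda(\Phi(Z,\bar W)-\Phi(W,\bar W)+S(W))}\,w_0^{-\alpha-1}\,\bar w_0^{-\alpha}\,b(p,\bar w,\lambda\bar w_0)\,dV,
\end{equation}
where the formal integral is taken at $W=Z$ and the sign does not depend on $b$.
\end{step}

Let $X$ be a real vector field near $p$ that is tangent to the level sets of $r$ and satisfies $\partial r(X)=i$ at $p$. Then
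\[
X\bigl(t\,r(p,\bar w)+\lambda\,r(w,\bar p)\bigr)=i(\lambda-t)+O\bigl((t+\lambda)|w-p|\bigr).
\]
The exponentials are bounded on $\bO$ by~\eqref{eq:phase}. Integrating by parts along $X$ shows that the inner integral is $O((t+\lambda)^{-\infty})$ when $t\notin[\lambda/2,2\lambda]$. This proves convergence.

The same argument gives two facts for later use. First, the estimate remains true, uniformly, if $p$ is replaced by a nearby point $z\in\bO$ in $r(p,\bar w)$ and $b(p,\bar w,t)$. Second, $\int uf_\lambda\,d\mu_\alpha=O(\lambda^{-\infty})$ for every $u\in C^\infty(\bO)$.

Now set $t=\lambda s$ and insert a cutoff $\chi_1(s)$, equal to $1$ on $[\frac12,2]$ and supported in $[\frac13,3]$. Use~\eqref{eq:fourier} with
\[
\tau=\lambda\sigma,\qquad \sigma=\tfrac12(1+s)+i\theta .
\]
Modulo $O(\lambda^{-\infty})$ we get
\[
\Lambda_b=\frac{\lambda^{1-\alpha}}{2\pi}\iiint e^{\lambda\Psi}\,\sigma^{-\alpha-1}\,b(p,\bar w,\lambda s)\,\chi(w)\chi_1(s)\,dV(w)\,ds\,d\theta,
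\]
where $w$ now ranges over a full neighborhood of $p$, and
\[
\Psi=\sigma\,r(w)-s\,r(p,\bar w)-r(w,\bar p).
\]

By~\eqref{eq:phase} and the choice of $\operatorname{Re}\sigma$, we have $\operatorname{Re}\Psi\leq-c'|w-p|^2$ with $c'>0$. For large $|\theta|$ we have $|d_w\Psi|\geq c''|\theta|$, so integration by parts in $w$ lets us restrict $\theta$ to a compact interval. At $w=p$,
\[
d_w\Psi=(\sigma-1)\,\partial r+(\sigma-s)\,\dbar r .
\]
Hence the only point where $\operatorname{Re}\Psi$ and $d\Psi$ both vanish is $w=p$, $s=\sigma=1$.

At this point make the complex formal change of variables
\[
\bar w_0=s,\qquad w_0=\sigma/s,
\]
treating $w_0$ and $\bar w_0$ as independent. Since $\Phi(W,\bar W)=-w_0\bar w_0\,r(w,\bar w)$, the phase becomes
\[
\Psi=\Phi(Z,\bar W)-\Phi(W,\bar W)+S(W).
\]
In its Hessian, the block of second $\bar W$-derivatives is zero and the mixed block is $-(\Phi_{I\bar J})$. So the critical point is nondegenerate. Finally,
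\[
\frac{ds\,d\theta}{2\pi}=\pm\frac{\bar w_0\,dw_0\,d\bar w_0}{2\pi i}=\pm\frac{\bar w_0}\pi\,dV(w_0).
\]
Now~\eqref{eq:ambient-integral} follows from (F1) and (F2).

\begin{step}\label{step:candidate}
Let $b^\sharp=\pi^{-n}J[r]\sum_j\tilde a_jt^{n+\alpha-j}$. There is a sign $\epsilon(p)$ such that $\Lambda_{b^\sharp}=\epsilon(p)+O(\lambda^{-\infty})$. For any symbol $b$ of order $m$,
\begin{equation}\label{eq:leading}
\Lambda_b(p,\lambda)=\epsilon(p)\,\frac{\pi^nb_0(p)}{J[r](p)}\,\lambda^{m-n-\alpha}+O(\lambda^{m-n-\alpha-1}).
\end{equation}
\end{step}

By~\eqref{eq:homogeneity} and the formula for $\det(\Phi_{I\bar J})$,
\[
B(Z,\bar W,\lambda)=-\Bigl(\frac\lambda\pi\Bigr)^{n+1}\bar w_0^n\,J[r](p,\bar w)\sum_j\tilde a_j(p,\bar w)\,(\lambda\bar w_0)^{-j}
=-\frac{\lambda^{1-\alpha}}\pi\,\bar w_0^{-\alpha}\,b^\sharp(p,\bar w,\lambda\bar w_0).
\]
Moreover, $S(Z)=0$, and
\[
S(W)-\Phi(W,\bar Z)=(w_0-1)\,r(w,\bar p)
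\]
vanishes to second order at $Z$. So, up to sign, the right-hand side of~\eqref{eq:ambient-integral} for $b^\sharp$ is the integral of Proposition~\ref{prop:reproducing} with $G=w_0^{-\alpha-1}$. Its value is $\pm1$.

For a general $b$, the leading term of~\eqref{eq:ambient-integral} is $b_0(p)\lambda^{m-n-\alpha}$ times a factor independent of $b$. Comparing with $b^\sharp$ gives~\eqref{eq:leading}.

\begin{step}\label{step:true}
Let $b^K$ be the symbol of $K_\alpha$ in Theorem~\ref{thm:BS}. Then $\Lambda_{b^K}=1+O(\lambda^{-\infty})$, and $\epsilon(p)=1$.
\end{step}

Let $\Pi$ be the operator with kernel $K_\alpha$. Insert~\eqref{eq:BS} in $(\Pi f_\lambda)(z)$ and let $z\in\Omega$ tend to $p$. By the two facts noted in Step~\ref{step:expansion},
\[
(\Pi f_\lambda)(p)=\Lambda_{b^K}(p,\lambda)+O(\lambda^{-\infty}).
\]

On $\bO\cap\operatorname{supp}\chi$ we have $\operatorname{Re}r(w,\bar p)\geq\frac c2|w-p|^2$. Both $\dbar\chi$ and $\dbar_wr(w,\bar p)$ vanish to infinite order at $p$. Hence $\dbar f_\lambda=O(\lambda^{-\infty})$ in $C^\infty(\bO)$. So $f_\lambda$ differs by $O(\lambda^{-\infty})$ in $C^\infty(\bO)$ from a holomorphic function, namely its Bergman projection. The operator $\Pi$ fixes that function and is continuous on $C^\infty(\bO)$. Therefore
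\[
(\Pi f_\lambda)(p)=f_\lambda(p)+O(\lambda^{-\infty})=1+O(\lambda^{-\infty}).
\]

By~\eqref{eq:leading} it follows that $b_0^K(p)=\epsilon(p)\pi^{-n}J[r](p)$. As $K_\alpha(z,z)\geq0$, we must have $\epsilon(p)=1$.

\begin{step}
Proof of Theorem~\ref{thm:main}.
\end{step}

Let $b=b^K-b^\sharp$. By Steps~\ref{step:candidate} and~\ref{step:true}, $\Lambda_b(p,\lambda)=O(\lambda^{-\infty})$ for every $p\in\dO$. Let $m$ be the order of $b$. By~\eqref{eq:leading}, its leading coefficient vanishes on $\dO$, so $b_0=ru$ with $u$ smooth.

Replace the term $ru\,t^m$ of $b$ by $m\,u\,t^{m-1}$. Integration by parts in $t$ shows that $\int_1^\infty e^{-tr}b\,dt$ changes by a function smooth up to $\dO$. It also shows that $\Lambda_b$ changes by $O(\lambda^{-\infty})$. Indeed, by~\eqref{eq:ambient-integral} we may use $r(p,\bar w)u(p,\bar w)$ as the polarization of $b_0$, and the boundary term at $t=1$ is the integral of $f_\lambda$ against a smooth function.

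We have thus lowered the order of $b$ by one, and we can repeat the argument. Modulo smooth functions, $\int_1^\infty e^{-tr}b\,dt$ is therefore given by symbols of arbitrarily low order. So it is smooth up to $\dO$. By Theorem~\ref{thm:BS} this is~\eqref{eq:main}, and the proof is complete. \qed

\end{document}
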